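\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\aPhi}{\overline{\Phi}}

\title{On Smoothed Gap Sequences and the Average Case of Shellsort}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that Shellsort, with suitable gaps, sorts $n$ elements in $O(n\log n)$ time on average. Whether this is possible is a long-standing question. The best bound known to us, for any choice of gaps, was Pratt's $O(n\log^2 n)$.

The proof is a smoothed analysis in which the noise is added to the gaps. Take any geometrically growing gap sequence, and replace every large gap by a random nearby integer without small prime factors. We show that the expected running time is then $O(n\log n)$ on every input. Almost all outcomes of the noise are therefore gap sequences with optimal average running time.

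For a fixed number $p\ge 3$ of passes, we obtain $O(n^{1+4/(2p+1)}\log^2 n)$. Together with the lower bound of Jiang, Li, and Vit\'anyi, this shows that the best average-case exponent is $1+\Theta(1/p)$. The best worst-case exponent is $1+\Theta(1/\sqrt p)$.

Finally, we show that three passes can sort in $O(n^{3/2})$ time on average. This improves Janson and Knuth's bound of $O(n^{23/15})$ to the value that they conjectured.
\end{abstract}

\section{Introduction}

Shellsort~\cite{Shell} sorts an array in several passes. A pass with \emph{gap} $h$ runs insertion sort on each of the $h$ subsequences formed by taking every $h$-th element, and the last pass has gap $1$. The algorithm dates from 1959 and takes a few lines of code. Its running time depends on the gaps in a way that is only partly understood.

The worst case is known fairly precisely: $O(n\log^2 n)$ can be achieved, and $O(n\log n)$ cannot. In experiments, however, gaps that grow roughly geometrically perform far better than their worst-case guarantees. This leads to the main open question about the algorithm~\cite{Knuth,Sedgewick,JLV}: \emph{is there a choice of gaps for which Shellsort takes $O(n\log n)$ time on average?} The difficulty is that the array is no longer uniformly random after the first pass. Its distribution after three or more passes has resisted analysis.

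We answer the question affirmatively without determining this distribution. Our argument resembles the smoothed analysis~\cite{ST} of Hoare's find by Fouz, Kufleitner, Manthey, and Zeini~Jahromi~\cite{FKMZ}. They perturb an adversarial sequence by additive noise and split it into parts. The elements inside a certain window are uniformly distributed, so they behave as in the average case. The elements outside the window are few, so a crude bound suffices for them.

We treat a single pass of Shellsort similarly, with two differences. First, the noise is added to the gap, which gives every pass fresh randomness however the earlier passes have arranged the array. Second, we split the array at all scales simultaneously. Inside a window, a noisy gap distributes the elements among the subsequences almost as evenly as a uniformly random assignment would. This follows from the large sieve inequality of analytic number theory.

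\subsection{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and $x_+=\max(x,0)$. An \emph{array} is a permutation $s=(s_1,\dots,s_n)$ of $[n]$. The average case refers to the uniform distribution on arrays. Logarithms are to base $2$.

\paragraph{Passes and Their Cost.}
An \emph{$h$-pass} sorts, for each residue $r$ modulo $h$, the elements at the positions $i\equiv r \pmod h$. We call these positions \emph{class $r$}. The \emph{cost} of the pass is $n$ plus the number of pairs $i<j$ with $i\equiv j\pmod h$ and $s_i>s_j$. The cost bounds the number of comparisons made by insertion sort and, up to a constant factor, the running time. The cost of Shellsort is the total cost of its passes.

\paragraph{Cuts and Misplaced Positions.}
As in the zero-one principle~\cite{Knuth}, we look at one threshold at a time. Fix a \emph{cut} $k\in\{0,\dots,n\}$, and let
\[
  f_i=\mathbf 1[s_i>k]-\mathbf 1[i>k]\quad\text{for } i\in[n],\qquad f_i=0\quad\text{for } i\in\Z\setminus[n].
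\]
Position $i$ is \emph{misplaced} if $f_i\ne0$. Misplaced positions have $f_i=1$ to the left of the cut and $f_i=-1$ to the right of it, and $\sum_i f_i=0$. The \emph{distance} of position $i$ from the cut is $d(i)=k+1-i$ for $i\le k$ and $d(i)=i-k$ for $i>k$. For $\gamma\ge0$, let
\[
  \Phi_\gamma(s,k)=\sum_i |f_i|\,d(i)^\gamma
  \qquad\text{and}\qquad
  \aPhi_\gamma(s)=\frac1n\sum_{k=1}^{n-1}\Phi_\gamma(s,k).
\]
Thus $\Phi_0$ counts the misplaced positions. There are none for $k=0$ or $k=n$, and we always have $\aPhi_\gamma\le n^{1+\gamma}$. At most $2R$ positions have distance at most $R$, so for every $R>0$,
\begin{equation}\label{eq:count}
  \aPhi_0(s)\le 2R+R^{-\gamma}\,\aPhi_\gamma(s).
\end{equation}

\paragraph{Perturbation Model: Noisy Gaps.}
An integer is \emph{$z$-rough} if it has no prime factor less than or equal to $z$. Let $1<\alpha\le\beta$ and $0<\delta\le\min(1,\alpha-1)$ be constants. An adversary chooses real \emph{base gaps} $1=b_0<b_1<\dots$ with $\alpha\le b_{t+1}/b_t\le\beta$ for all $t$.

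For a constant $z\ge2$, let $P$ be the product of the primes up to $z$, and let $t_0\ge1$ be the first index with $b_{t_0}\ge P/\delta$. For each $t\ge t_0$ independently, draw $h_t$ uniformly from the $z$-rough integers in $(b_t,(1+\delta)b_t]$. The \emph{perturbed sequence} is
\[
  1<h_{t_0}<h_{t_0+1}<\cdots .
\]
To sort $n$ elements, Shellsort uses the gaps $h_t$ with $b_t<n$ in decreasing order, followed by the gap $1$. For example, with $b_t=2^t$ and $\delta=1$, it uses one random rough gap between any two consecutive large powers of two.

Only the following properties of a noisy gap will matter. For real $H,z,L\ge1$, a random integer $h$ is \emph{$(H,z,L)$-spread} if it is always $z$-rough, it always lies in $(H,2H]$, and it takes no value with probability greater than $L/H$.

\paragraph{The Large Sieve.}
For $y\colon\Z\to\mathbb R$ with finite support, let $\hat y(x)=\sum_j y_j e^{2\pi\mathrm{i}jx}$. We use the following form of the large sieve inequality~\cite{MV}. If $y$ is supported on an interval of at most $N$ integers, then for every $Q\ge1$,
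\begin{equation}\label{eq:sieve}
  \sum_{1\le q\le Q}\ \sum_{\substack{1\le a\le q\\ \gcd(a,q)=1}}|\hat y(a/q)|^2\le (N+Q^2)\,\|y\|_2^2 .
\end{equation}

\subsection{Known Results}

Pratt~\cite{Pratt} proved that the gaps $2^i3^j$ give $O(n\log^2n)$ time on every input. With $p$ passes, the worst-case time can be made $n^{1+O(1/\sqrt p)}$, by constructions of Incerpi and Sedgewick and of Chazelle~\cite{IS,Sedgewick}. Plaxton, Poonen, and Suel~\cite{PPS} showed that this dependence on $p$ is optimal, and that every gap sequence needs $\Omega(n(\log n/\log\log n)^2)$ time in the worst case.

For the average case, Knuth~\cite[Section~5.2.1]{Knuth} showed that the best two-pass algorithm takes $\Theta(n^{5/3})$ time. Yao~\cite{Yao} analyzed three passes with gaps $(h,g,1)$. Janson and Knuth~\cite{JK} sharpened his analysis to obtain $O(n^{23/15})$. They also made a conjecture that would give $O(n^{3/2})$ for $h\approx n^{1/2}$ and $g\approx n^{1/4}$. Jiang, Li, and Vit\'anyi~\cite{JLV} proved the average-case lower bound $\Omega(pn^{1+1/p})$ for all sequences of $p\le\log n$ gaps, and Vit\'anyi~\cite{Vitanyi} gave a refinement that depends on the gaps. For many passes, we know of no average-case upper bound that improves on the worst-case bounds above.

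Goodrich's randomized Shellsort~\cite{Goodrich} sorts in $O(n\log n)$ time with high probability. It is a different algorithm: it compares blocks of the array along random matchings, and it does not perform $h$-passes. Its analysis also follows the misplaced elements for one threshold according to their distance from the cut.

\subsection{New Results}

We first analyze a single pass (Section~\ref{sec:pass}). For any array, a noisy gap reduces the expectation of $\aPhi_{1/2}$ by as large a constant factor as we wish, until the misplaced positions are within a constant number of gaps of the cut.

From this, we deduce that the perturbed sequence has expected cost $O(n\log n)$ on every input (Section~\ref{sec:main}). Hence, for every $n$, there are fixed gaps with average cost $O(n\log n)$, which is optimal for any comparison-based algorithm. Moreover, a single infinite gap sequence achieves this bound for all $n$ outside a set of density zero.

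We then turn to a fixed number of passes (Section~\ref{sec:fixed}) and to three passes (Section~\ref{sec:three}). As in~\cite{Knuth,JK}, the gaps in these two sections depend on $n$. Table~\ref{tab} compares the bounds.

\begin{table}[t]
\centering
\begin{tabular}{llll}
\toprule
passes & lower bound & earlier upper bound & this paper\\
\midrule
$3$ & $\Omega(n^{4/3})$ & $O(n^{23/15})$ & $O(n^{3/2})$\\
fixed $p\ge4$ & $\Omega(n^{1+1/p})$ & $n^{1+O(1/\sqrt p)}$ & $O(n^{1+4/(2p+1)}\log^2n)$\\
unrestricted & $\Omega(n\log n)$ & $O(n\log^2n)$ & $O(n\log n)$\\
\bottomrule
\end{tabular}
\caption{Average cost of Shellsort with the best choice of gaps. The new bounds in the last two rows also hold for every single input, in expectation over random gaps.}
\label{tab}
\end{table}

\section{Smoothed Analysis of a Single Pass}\label{sec:pass}

The goal of this section is the following contraction property.

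\begin{theorem}\label{thm:pass}
Let $s$ be any array, let $h$ be $(H,z,L)$-spread, and let $s'$ be the result of an $h$-pass on $s$. Then
\[
  \E\,\aPhi_{1/2}(s')\le 1000\sqrt{L/z}\,\Bigl(\aPhi_{1/2}(s)+(zH)^{3/2}\Bigr).
\]
\end{theorem}

The intuition is as follows. Within a class, misplaced positions on opposite sides of the cut cancel. If $m>h$ misplaced positions were assigned to the $h$ classes at random, about $\sqrt{mh}$ of them would survive. So a pass should replace $m/h$ by its square root, while moving to the next gap multiplies $m/h$ only by a constant.

Section~\ref{ssec:det} makes the cancellation precise. Section~\ref{ssec:window} compares a noisy gap with a random assignment inside a window, and Section~\ref{ssec:all} combines the windows.

\subsection{Cost and Effect of a Pass}\label{ssec:det}

The first lemma is a variant of the familiar bound on inversions by total displacement~\cite{DG}.

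\begin{lemma}\label{lem:cost}
An $h$-pass on $s$ costs at most $n\bigl(1+2\aPhi_0(s)/h\bigr)$.
\end{lemma}

\begin{proof}
Position $i$ is misplaced for exactly $|s_i-i|$ cuts. Thus $n\aPhi_0(s)=\sum_i|s_i-i|$.

Let $i<j$ lie in the same class, with $s_i>s_j$. Then $(s_i-i)+(j-s_j)>j-i$. If $s_i-i>(j-i)/2$, we charge the pair to $i$. Otherwise $j-s_j>(j-i)/2$, and we charge it to $j$. All pairs charged to a position $i$ have their other position on the same side of $i$, less than $2|s_i-i|$ away, and in the class of $i$. So at most $2|s_i-i|/h$ pairs are charged to $i$.
\end{proof}

For a fixed cut, the effect of a pass is determined by the \emph{class sums}
\[
  C_r=\sum_{i\equiv r\ (\mathrm{mod}\ h)}f_i .
\]

\begin{lemma}\label{lem:effect}
Fix a cut $k$, and let $s'$ be the result of an $h$-pass on $s$. Then class $r$ of $s'$ has exactly $|C_r|$ misplaced positions, and the $l$-th nearest of them has distance in $((l-1)h,\,lh]$. Furthermore, $\Phi_\gamma(s',k)\le\Phi_\gamma(s,k)$ for all $\gamma\ge0$.
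\end{lemma}

\begin{proof}
Suppose that class $r$ has $a$ positions that are at most $k$ and holds $a'$ elements that are at most $k$. Then $C_r=a-a'$. After the pass, these $a'$ elements occupy the first $a'$ positions of the class. If $C_r\ge0$, the misplaced positions are therefore the last $C_r$ positions of the class before the cut. If $C_r<0$, they are the first $|C_r|$ positions after the cut. This proves the first claim.

Before the pass, the class had at least $|C_r|$ misplaced positions on the same side of the cut. Afterwards it has only the $|C_r|$ nearest ones. This proves the second claim.
\end{proof}

\subsection{Positions Within a Window}\label{ssec:window}

For $y\colon\Z\to\mathbb R$ with finite support, let $A_hy$ be the vector of centered class sums, indexed by the residues modulo $h$:
\[
  (A_hy)_r=\sum_{i\equiv r\ (\mathrm{mod}\ h)}y_i-\frac1h\sum_i y_i .
\]
If the positions were assigned to classes uniformly at random, then $\|A_hy\|_2^2$ would be about $\|y\|_2^2$. The next lemma shows that a spread gap loses only a factor of $O(L)$, as long as $y$ lives in a window of length $O(zH)$. The computation follows the usual derivation of the Barban--Davenport--Halberstam theorem from the large sieve~\cite[Chapter~29]{Davenport}. Roughness removes the small moduli.

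\begin{lemma}\label{lem:window}
Let $h$ be $(H,z,L)$-spread, and let $y$ be fixed and supported on an interval of at most $N$ integers. Then
\[
  \E\,\|A_hy\|_2^2\le 2L\Bigl(4+\frac N{zH}\Bigr)\|y\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $G_q$ denote the inner sum in~\eqref{eq:sieve}, and let $Q=2H$. We apply Parseval's identity modulo $h$ and write each fraction $a/h$ in lowest terms:
\[
  \|A_hy\|_2^2=\frac1h\sum_{a=1}^{h-1}|\hat y(a/h)|^2=\frac1h\sum_{q\mid h,\ q>1}G_q .
\]
Every divisor $q>1$ of $h$ satisfies $z<q\le Q$. The interval $(H,2H]$ contains at most $2H/q$ multiples of $q$, so $\Prob(q\mid h)\le2L/q$. Hence
\[
  \E\,\|A_hy\|_2^2\le\frac{2L}H\sum_{z<q\le Q}\frac{G_q}q .
\]
We insert $\frac1q=\frac1Q+\int_q^Q x^{-2}\,\mathrm dx$ and use~\eqref{eq:sieve}:
\[
  \sum_{z<q\le Q}\frac{G_q}q
  \le\Bigl(\frac{N+Q^2}Q+\int_z^Q\frac{N+x^2}{x^2}\,\mathrm dx\Bigr)\|y\|_2^2
  \le\Bigl(\frac Nz+2Q\Bigr)\|y\|_2^2 .
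\]
Since $Q=2H$, the lemma follows.
\end{proof}

\subsection{Positions at All Distances}\label{ssec:all}

The misplaced positions need not lie in a short window, so we split them into \emph{shells}. Fix a cut, and let $R=zH$. Let $f^{(0)}$ be the restriction of $f$ to the positions with $d(i)\le R$. For $j\ge1$, let $f^{(j)}$ be the restriction of $f$ to the positions with $2^{j-1}R<d(i)\le2^jR$. Let $m_j$ be the number of misplaced positions in shell $j$, so that $m_j=\|f^{(j)}\|_1=\|f^{(j)}\|_2^2$.

\begin{lemma}\label{lem:shells}
Let $h$ be $(H,z,L)$-spread. The vector of class sums is $C=\sum_jA_hf^{(j)}$. For every $j\ge0$,
\[
  \E\,\|A_hf^{(j)}\|_2^2\le12L\,2^jm_j
  \qquad\text{and}\qquad
  \|A_hf^{(j)}\|_1\le2m_j .
\]
\end{lemma}

\begin{proof}
We have $C=A_hf$ because $\sum_if_i=0$, and $A_h$ is linear. The first bound is Lemma~\ref{lem:window} with $N=2^{j+1}R$. The second is the triangle inequality.
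\end{proof}

To count the misplaced positions that end up beyond a given distance, we use the first bound for the near shells and the second for the far shells. The boundary between near and far grows with the distance in question, as in the proof of the Marcinkiewicz interpolation theorem.

\begin{proof}[Proof of Theorem~\ref{thm:pass}]
It suffices to prove the inequality for $\Phi_{1/2}(\cdot,k)$ with a fixed cut $k$. Let $\lambda=\lceil L\rceil$. For $J\ge0$, let $X_J$ be the number of misplaced positions of $s'$ with distance greater than $2^J\lambda h$. By Lemma~\ref{lem:effect},
\[
  X_J=\sum_r\bigl(|C_r|-2^J\lambda\bigr)_+ .
\]
Write $C=u+v$, where $u=\sum_{j\le J}A_hf^{(j)}$ and $v=\sum_{j>J}A_hf^{(j)}$. Since $(x-a)_+\le x^2/(4a)$ for all $a>0$, we get
\[
  X_J\le\frac{\|u\|_2^2}{4\cdot2^J\lambda}+\|v\|_1 .
\]
We have $\sum_{l\ge0}2^{-l/4}<7$. Thus the Cauchy--Schwarz inequality gives
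\[
  \|u\|_2^2\le7\sum_{j\le J}2^{(J-j)/4}\,\|A_hf^{(j)}\|_2^2 .
\]
With Lemma~\ref{lem:shells} and $\lambda\ge L$, this yields
\[
  \E X_J\le21\sum_{j\le J}2^{-3(J-j)/4}\,m_j+2\sum_{j>J}m_j .
\]
Let $M=\sum_j2^{j/2}m_j$. We multiply by $2^{J/2}$, sum over $J$, and exchange the order of summation:
\begin{equation}\label{eq:tails}
  \sum_{J\ge0}2^{J/2}\,\E X_J
  \le M\Bigl(21\sum_{l\ge0}2^{-l/4}+2\sum_{l\ge1}2^{-l/2}\Bigr)\le152M .
\end{equation}

By Lemma~\ref{lem:effect}, $s'$ has at most $\sum_jm_j\le M$ misplaced positions. Each one with distance at most $\lambda h$ contributes at most $\sqrt{\lambda h}$ to $\Phi_{1/2}(s',k)$. Each one with distance in $(2^J\lambda h,\,2^{J+1}\lambda h]$ contributes at most $\sqrt{2^{J+1}\lambda h}$ and is counted by $X_J$. Since $\lambda h\le4LH$, inequality~\eqref{eq:tails} implies
\[
  \E\,\Phi_{1/2}(s',k)\le2\sqrt{LH}\,\bigl(1+152\sqrt2\bigr)M\le500\sqrt{LH}\,M .
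\]

Finally, $m_0\le2R$, and every position in a shell $j\ge1$ satisfies $2^{j/2}\le\sqrt{2d(i)/R}$. Therefore
\[
  M\le2R+\sqrt{2/R}\;\Phi_{1/2}(s,k)\le\frac2{\sqrt R}\Bigl(R^{3/2}+\Phi_{1/2}(s,k)\Bigr).
\]
Substituting $R=zH$ completes the proof.
\end{proof}

\section{Shellsort with Noisy Gaps: The Optimal Bound}\label{sec:main}

Let $\mu$ be any probability distribution on arrays of length $n$, for instance the uniform distribution or a single array. Let $T_\mu$ be the cost of Shellsort with the perturbed sequence, averaged over an input drawn from $\mu$ independently of the gaps. Thus $T_\mu$ is a random variable that depends only on the gaps.

\begin{theorem}\label{thm:main}
For all $\alpha,\beta,\delta$ as in the perturbation model, there are constants $z$ and $c$ such that, for all base gaps, all $n\ge2$, and all $\mu$,
\[
  \E\,T_\mu\le c\,n\log n
  \qquad\text{and}\qquad
  \Prob\bigl(T_\mu>c\,n\log n\bigr)\le\frac c{\log^2n}.
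\]
\end{theorem}

We prove the first bound in Section~\ref{ssec:exp}. Section~\ref{ssec:fix} contains the second bound and the consequences for fixed gap sequences. Throughout, constants may depend on $\alpha$, $\beta$, and $\delta$.

\subsection{Expected Cost}\label{ssec:exp}

Theorem~\ref{thm:pass} is useful when $L$ is much smaller than $z$. This can be arranged because the density of the $z$-rough integers decreases only logarithmically in $z$.

\begin{lemma}\label{lem:spread}
For every $t\ge t_0$, the gap $h_t$ is $(b_t,z,L)$-spread, where $L=O(\log z)$ does not depend on $t$.
\end{lemma}

\begin{proof}
Among any $P$ consecutive integers, exactly $\kappa P$ are $z$-rough, where $\kappa=\prod_{q\le z,\ q\text{ prime}}(1-1/q)$. By Mertens' theorem, $\kappa=\Theta(1/\log z)$. The interval $(b_t,(1+\delta)b_t]$ has length $\delta b_t\ge P$. So it contains at least $\lfloor\delta b_t/P\rfloor\,\kappa P\ge\kappa\delta b_t/2$ rough integers, and we can take $L=2/(\kappa\delta)$.
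\end{proof}

Let $\theta=\beta^{3/2}>1$. By Lemma~\ref{lem:spread}, we can fix $z$ so large that
\[
  \eta:=1000\,\theta\sqrt{L/z}\le\frac1{2\theta^3}.
\]
Let $B=\eta z^{3/2}$. From now on, $z$, $P$, and $B$ are constants. Since $b_{t_0}\le\beta P/\delta$ is bounded, we may assume that $n>b_{t_0}$.

Let $t_1$ be the last index with $b_{t_1}<n$. The number of passes with a random gap is $\tau=t_1-t_0+1=\Theta(\log n)$. For $t_0\le t\le t_1$, let $s^{(t)}$ be the array just before the $h_t$-pass. Let $s^{(t_0-1)}$ be the array just before the final pass. For $t_0-1\le t\le t_1$, define
\[
  Z_t=b_t^{-3/2}\;\E_{s\sim\mu}\,\aPhi_{1/2}\bigl(s^{(t)}\bigr).
\]
This is a function of $h_{t+1},\dots,h_{t_1}$. We write $\E_t$ for the expectation conditioned on these gaps.

\begin{lemma}\label{lem:drift}
We have $Z_{t_1}\le\theta$. For $t_0\le t\le t_1$, we have
\[
  Z_{t-1}\le\theta Z_t\qquad\text{and}\qquad\E_tZ_{t-1}\le\eta Z_t+B .
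\]
Furthermore, $T_\mu=O\bigl(n\sum_{t=t_0-1}^{t_1}(1+Z_t)\bigr)$.
\end{lemma}

\begin{proof}
The first claim follows from $\aPhi_{1/2}\le n^{3/2}$ and $n\le b_{t_1+1}\le\beta b_{t_1}$.

Next, $b_t^{3/2}\le\theta\,b_{t-1}^{3/2}$, and a pass never increases $\aPhi_{1/2}$ by Lemma~\ref{lem:effect}. This gives $Z_{t-1}\le\theta Z_t$. The gap $h_t$ is independent of the input and of the earlier gaps. So we can apply Theorem~\ref{thm:pass} with $H=b_t$ to $s^{(t)}$ and average over $\mu$. This gives $\E_tZ_{t-1}\le\eta(Z_t+z^{3/2})$.

Finally, inequality~\eqref{eq:count} with $R=b_t$ shows that $\E_{s\sim\mu}\,\aPhi_0(s^{(t)})\le b_t(2+Z_t)$. By Lemma~\ref{lem:cost} and $h_t>b_t$, the $h_t$-pass costs at most $n(5+2Z_t)$ on average over $\mu$. In the same way, the final pass costs at most $b_{t_0-1}\,n(5+2Z_{t_0-1})$, and $b_{t_0-1}<P/\delta$ is bounded.
\end{proof}

Since $\eta\le1/2$, induction downwards from $t_1$ gives $\E Z_t\le\max(\theta,2B)$ for all $t$. Hence $\E\,T_\mu=O(n\tau)=O(n\log n)$. This is the first bound of Theorem~\ref{thm:main}.

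\subsection{Fixed Gap Sequences}\label{ssec:fix}

One unlucky gap can increase $Z_t$ only by the factor $\theta$, and the following gaps are likely to repair the damage. This yields bounded fourth moments and, in turn, the second bound of Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:conc}
With probability $1-O(\tau^{-2})$, we have $\sum_tZ_t\le2\theta+2(B+1)\tau$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:drift}, $Z_{t-1}^4\le\theta^3Z_t^3\,Z_{t-1}$. Together with $\eta\theta^3\le1/2$ and H\"older's inequality, this gives
\[
  \E Z_{t-1}^4\le\theta^3\,\E\bigl[Z_t^3(\eta Z_t+B)\bigr]
  \le\tfrac12\,\E Z_t^4+\theta^3B\,\bigl(\E Z_t^4\bigr)^{3/4}.
\]
By induction, $\E Z_t^4\le\max(\theta,2\theta^3B)^4$ for all $t$.

The variables $\xi_t=Z_{t-1}-\E_tZ_{t-1}$, for $t=t_1,\dots,t_0$, are therefore martingale differences with bounded fourth moments. Burkholder's inequality~\cite[Theorem~2.10]{HH} states that $\E(\sum_t\xi_t)^4=O\bigl(\E(\sum_t\xi_t^2)^2\bigr)$. The right-hand side is $O(\tau^2)$ by the Cauchy--Schwarz inequality. Thus Markov's inequality gives $\Prob(\sum_t\xi_t>\tau)=O(\tau^{-2})$.

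Summing $Z_{t-1}\le\frac12Z_t+B+\xi_t$ over $t$ and adding $Z_{t_1}\le\theta$, we obtain
\[
  \tfrac12\sum_tZ_t\le\theta+B\tau+\sum_t\xi_t .
\]
The lemma follows.
\end{proof}

Lemmas~\ref{lem:drift} and~\ref{lem:conc} complete the proof of Theorem~\ref{thm:main}. We can now answer the question from the introduction.

\begin{corollary}\label{cor:avg}
There is a constant $c$ with the following properties.
\begin{enumerate}
\item For every $n\ge2$, there is a sequence of $O(\log n)$ gaps with which Shellsort has average cost at most $c\,n\log n$.
\item There is an infinite gap sequence with which Shellsort has average cost at most $c\,n\log n$ for all $n$ outside a set of natural density zero. The perturbed sequence has this property with probability $1$.
\end{enumerate}
\end{corollary}

\begin{proof}
We apply Theorem~\ref{thm:main} with the uniform distribution $\mu$. For the first claim, choose an outcome of the gaps with $T_\mu\le\E\,T_\mu$.

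For the second claim, let $\varepsilon_j$ be the fraction of the integers $n\in(2^j,2^{j+1}]$ for which the average cost exceeds $c\,n\log n$. Then $\E\,\varepsilon_j\le c/j^2$ for $j\ge1$. Thus, with probability $1$, the sum $\sum_j\varepsilon_j$ is finite and $\varepsilon_j\to0$. In this case, the exceptional set has density zero.
\end{proof}

The number of passes is also of optimal order: by the lower bound of Jiang, Li, and Vit\'anyi~\cite{JLV}, an average cost of $O(n\log n)$ is impossible with $o(\log n)$ passes.

\section{Shellsort with a Fixed Number of Passes}\label{sec:fixed}

With few passes, logarithmic factors matter less. We can then use random primes as gaps and work with $\aPhi_1$.

\begin{theorem}\label{thm:fixed}
Let $p\ge3$ be fixed. For all sufficiently large $n$, there is a distribution on decreasing sequences of $p$ gaps for which Shellsort has expected cost
\[
  O\bigl(n^{1+4/(2p+1)}\log^2n\bigr)
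\]
on every input. In particular, some fixed sequence of $p$ gaps achieves this bound on average.
\end{theorem}

In the following lemma, $w$ plays the role of the typical distance between an element and its final position.

\begin{lemma}\label{lem:prime}
There is an absolute constant $c_1\ge1$ such that the following holds for $n\ge2$ and $K=c_1\log n$. Let $s$ be a random array with $\E\,\aPhi_1(s)\le w^2$, where $w>0$.
\begin{enumerate}
\item A pass whose gap is always at least $H$ has expected cost at most $n(1+6w/H)$.
\item Let $1\le H\le n$, let $h$ be a uniformly random prime in $(H,2H]$ that is independent of $s$, and let $s'$ be the result of the $h$-pass. Then
\[
  \E\,\aPhi_1(s')\le K^2\max\bigl(Hw,\ w^2/H\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Inequality~\eqref{eq:count} with $R=w$ gives $\E\,\aPhi_0(s)\le3w$. The first claim now follows from Lemma~\ref{lem:cost}.

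By Chebyshev's estimate, $(H,2H]$ contains $\Omega(H/\log(2H))$ primes. So $h$ is $(H,H,L)$-spread with $L=O(\log n)$. Fix $s$ and a cut $k$, and form the shells of Section~\ref{ssec:all} with $R=H^2$. Only $O(\log n)$ shells contain misplaced positions. Hence Lemma~\ref{lem:shells} and the Cauchy--Schwarz inequality give
\[
  \E\,\|C\|_2^2=O(\log^2n)\sum_j2^jm_j=O(\log^2n)\bigl(\Phi_0(s,k)+\Phi_1(s,k)/H^2\bigr).
\]
By Lemma~\ref{lem:effect},
\[
  \Phi_1(s',k)\le\sum_r\sum_{l=1}^{|C_r|}lh\le2H\,\|C\|_2^2 .
\]
Averaging over $k$ and $s$, we obtain $\E\,\aPhi_1(s')=O(\log^2n)\,(3Hw+w^2/H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Let $\rho=n^{2/(2p+1)}$, so that $n=\rho^{p+1/2}$. For $t=1,\dots,p-1$, pass $t$ uses an independent random prime from $(H_t,2H_t]$. We choose $H_t$ and $w_t$ such that $\E\,\aPhi_1\le w_t^2$ after pass $t$. Initially, this holds with $w_0=n$.

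For $1\le t\le p-3$, let
\[
  H_t=\frac{w_{t-1}}{(K\rho)^2}\qquad\text{and}\qquad w_t=\frac{w_{t-1}}\rho .
\]
Here $w_{t-1}\ge\rho^{9/2}\ge(K\rho)^4$ for large $n$, which means that $H_t^2\ge w_{t-1}$. So the maximum in Lemma~\ref{lem:prime} is $H_tw_{t-1}$, and $K^2H_tw_{t-1}=w_t^2$ as required. Each of these passes has expected cost $O(nK^2\rho^2)$, and $w_{p-3}=\rho^{7/2}$.

For $t=p-2$ and $t=p-1$, let $H_t=\sqrt{w_{t-1}}$. Lemma~\ref{lem:prime} allows us to take $w_t=Kw_{t-1}^{3/4}$, that is,
\[
  w_{p-2}=K\rho^{21/8}\qquad\text{and}\qquad w_{p-1}=K^{7/4}\rho^{63/32}.
\]
For large $n$, both passes have expected cost $O(n\rho^{7/4})$, and $w_{p-1}\le\rho^2$. The final pass, with gap $1$, thus has expected cost $O(n\rho^2)$.

For large $n$, we also have $H_t>2H_{t+1}$ for all $t\le p-2$, so the gaps decrease. The total expected cost is $O(n\rho^2\log^2n)$.
\end{proof}

\section{Shellsort with Three Passes}\label{sec:three}

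For three passes, the randomness of the input gives a better bound than Theorem~\ref{thm:fixed}, and the gaps can be written down explicitly.

\begin{theorem}\label{thm:three}
Let $1<g<h\le n$ with $\gcd(g,h)=1$. The average cost of Shellsort with gaps $(h,g,1)$ is
\[
  O\Bigl(\frac{n^2}h+\frac{n^{3/2}h^{1/2}}g+ng\sqrt h+ng^2\Bigr).
\]
For $h=\Theta(n^{1/2})$ and $g=\Theta(n^{1/4})$, for example for $g=\lceil n^{1/4}\rceil$ and $h=g^2+1$, this is $O(n^{3/2})$.
\end{theorem}

Like Yao~\cite{Yao} and Janson and Knuth~\cite{JK}, we count the small elements in each class. We need only an upper bound, so means and variances suffice. The point is that each class modulo $h$ spreads its small elements over the classes modulo $g$ with an error of less than one, and these errors are independent.

\begin{proof}
Let $x_1,\dots,x_n,u$ be independent and uniform in $[0,1]$. Let $s_i$ be the rank of $x_i$ among $x_1,\dots,x_n$, and let $k$ be the number of $i$ with $x_i<u$. Then $s$ is a uniformly random array, and $k$ is uniform in $\{0,\dots,n\}$ and independent of $s$. Hence $\E\,\aPhi_0(s')\le2\,\E\,\Phi_0(s',k)$ for any array $s'$ obtained from $s$ by fixed passes.

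Call the elements $1,\dots,k$ \emph{small}. From now on, we condition on $u$. Then each position of $s$ holds a small element independently with probability $u$. All bounds below are uniform in $u$.

For any modulus $q$, the number of positions up to $k$ in a class differs from $k/q$ by at most one. So, by Lemma~\ref{lem:effect}, the array $s'$ after a $q$-pass satisfies
\begin{equation}\label{eq:classes}
  \Phi_0(s',k)\le q+\sum_{r\bmod q}\bigl|(\text{number of small elements in class }r)-k/q\bigr| .
\end{equation}

\emph{First pass.} Since $\aPhi_0\le n$, Lemma~\ref{lem:cost} bounds its cost by $O(n^2/h)$.

\emph{Second pass.} For $j\in[h]$, let $n_j\in\{\lfloor n/h\rfloor,\lceil n/h\rceil\}$ be the size of class $j$ modulo $h$, and let $S_j$ be its number of small elements. The $S_j$ are independent and binomially distributed with parameters $n_j$ and $u$, and their sum is $k$. Thus
\[
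  \E\,|S_j-k/h|\le\E\,|S_j-un_j|+1+\frac{\E\,|k-un|}h=O\bigl(\sqrt{n/h}\bigr).
\]
By~\eqref{eq:classes}, $\E\,\Phi_0=O(\sqrt{nh})$ after the first pass. By Lemma~\ref{lem:cost}, the second pass has average cost $O(n^{3/2}h^{1/2}/g)$.

\emph{Third pass.} After the first pass, the small elements occupy the positions $j+lh$ with $j\in[h]$ and $0\le l<S_j$. Fix a residue $r$ modulo $g$. The number of small elements in class $r$ is $k/g+\sum_{j=1}^hY_j(S_j)$, where
\[
  Y_j(S)=\bigl|\{l: 0\le l<S,\ j+lh\equiv r\ (\mathrm{mod}\ g)\}\bigr|-S/g .
\]
The second pass does not change this number. Since $h$ is invertible modulo $g$, the admissible $l$ form one residue class modulo $g$, and so $|Y_j(S)|<1$. By independence, the variance of $\sum_jY_j(S_j)$ is at most $h$.

To bound the mean, note that for fixed $S$, the values $Y_j(S)$ sum to zero over any $g$ consecutive $j$. The set $[h]$ splits into at most two intervals on which $n_j$, and hence the distribution of $S_j$, is constant. Cut these intervals into blocks of length $g$. Each complete block contributes zero to the mean, and fewer than $2g$ indices are left over. Therefore
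\[
  \E\,\Bigl|\sum_{j=1}^hY_j(S_j)\Bigr|\le\sqrt h+2g .
\]
By~\eqref{eq:classes}, $\E\,\Phi_0\le g(\sqrt h+2g+1)$ after the second pass. By Lemma~\ref{lem:cost}, the third pass has average cost $O(ng\sqrt h+ng^2)$.
\end{proof}

\section{Concluding Remarks}

Shellsort can sort in $O(n\log n)$ time on average, and an arbitrarily small relative perturbation of the large gaps of any geometric sequence is enough to achieve this. The result is asymptotic. Our constants are very large, mainly because $z$ is large and we use no gap between $1$ and $P/\delta$. The proof gives no bound for the unperturbed sequences used in practice.

The sequences of Corollary~\ref{cor:avg} are easy to sample, but they are not explicit. We also do not know whether one infinite sequence works for all $n$ without exception. Our argument shows that most gaps are good for any given distribution of arrays, and different values of $n$ lead to different distributions.

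For fixed $p$, the optimal average-case exponent lies between $1+1/p$ and $1+4/(2p+1)$. If every pass achieved the square-root cancellation described in Section~\ref{sec:pass}, and no more, the exponent would be $1+2/(p+1)$. This agrees with Knuth's $5/3$ for two passes and with the upper bound $3/2$ of Theorem~\ref{thm:three}. We conjecture that it is the correct value for all $p$.

\end{document}
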